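# On the topology of licci singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homotopy type of the Milnor fiber of every smoothable isolated singularity in the linkage class of a complete intersection, in arbitrary codimension. It is a bouquet of spheres of middle dimension and at most one further summand. This summand is $S^2$, $S^4$ or $\Sigma^2\mathbb{CP}^2$, and it is detected by Chern classes. We also prove Lefschetz theorems for licci germs of any dimension and for smooth projective licci varieties. Finally, we show that $\tau\le\mu$ for Gorenstein licci threefold singularities, with equality in the quasi-homogeneous case.

## 1. Introduction and results

By theorems of Milnor [Mi] and Hamm [Ha1], the Milnor fiber of a $d$-dimensional isolated complete intersection singularity is a bouquet of $d$-spheres. Other smoothable singularities can have vanishing cycles below the middle degree. Few general results restrict them, a basic one being that $b_1=0$ for normal singularities [GS].

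For determinantal smoothings, Zach proved a bouquet decomposition [Za1] and computed the cohomology below the middle degree [Za2]. In particular, for a Cohen–Macaulay threefold singularity in $(\mathbb C^5,0)$ which is not a complete intersection, $H^2$ is infinite cyclic and generated by the canonical class; see [FZ] for earlier cases. His computation uses the defining matrix: the regular locus of a generic determinantal variety is a homogeneous space.

We solve the corresponding problem for a class in which no such matrix is available. Two ideals $I,J\subset\mathcal O_{\mathbb C^N,0}$ of height $c$ are *linked* if $J=\mathfrak a:I$ and $I=\mathfrak a:J$ for an ideal $\mathfrak a$ generated by a regular sequence of length $c$. A germ $(X,0)\subset(\mathbb C^N,0)$ is *licci* if finitely many links lead from its ideal to a complete intersection. Licci germs are Cohen–Macaulay. They include all Cohen–Macaulay germs of codimension two [PS], all Gorenstein germs of codimension three [BE], and infinitely many further families in every codimension $c\ge3$.

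We call a Gorenstein germ of codimension $c$ *special* if its ideal is generated by $c+2$ elements, or if it is cut out by a regular sequence in a Gorenstein germ of embedding codimension three.

**Theorem 1.1.** *Let $(X,0)$ be an isolated licci singularity of dimension $d\ge2$ which is not a complete intersection. Let $M$ be the Milnor fiber of a smoothing.*

1. *If $(X,0)$ is not Gorenstein, then $d\le3$ and*
$$M\simeq S^2\vee\bigvee S^d .$$
*The class $c_1(M)$ takes the value $\pm1$ on the first summand.*

2. *If $(X,0)$ is Gorenstein, then $d\le6$ and*
$$M\simeq\begin{cases}\bigvee S^d& d=2,3,\\[2pt] S^4\vee\bigvee S^d& d=4,5,\text{ or } d=6\text{ and }X\text{ is special},\\[2pt] \Sigma^2\mathbb{CP}^2\vee\bigvee S^6& d=6\text{ and }X\text{ is not special}.\end{cases}$$
*For $d\ge 4$ the class $c_2(M)$ takes the value $\pm1$ on the $4$-cell of the first summand.*

Thus the homology below the middle degree depends only on the dimension and the Gorenstein property. The codimension and the number of equations play no role. All cases occur, and in the last one $M$ is not a bouquet of spheres.

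The bounds on $d$ are due to Huneke and Ulrich [HU2], and the case of codimension two is Zach's. To our knowledge the other cases are new as soon as the codimension is at least three, including the Gorenstein case in codimension three.

Theorem 1.1 comes from the following result, which assumes neither smoothability nor an isolated singularity. We write $X_{\rm reg}$ for the regular part of $X$ in a small ball.

**Theorem 1.2.** *Let $(X,0)$ be a licci germ which is not a complete intersection, and suppose that its singular locus has codimension $m\ge3$ in $X$. Then $m\le7$, and $m\le 4$ if $X$ is not Gorenstein. The space $X_{\rm reg}$ is simply connected, and $H_i(X_{\rm reg};\mathbb Z)=0$ for $0<i\le m-2$, with exactly two exceptions:*

1. *if $X$ is not Gorenstein and $m=4$, then $H_2\cong\mathbb Z$ and $c_1$ generates $H^2$;*
2. *if $X$ is Gorenstein and $m\ge6$, then $H_4\cong\mathbb Z$ and $c_2$ generates $H^4$.*

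An algebraic forerunner of the statements in degree two is the theorem of Huneke and Ulrich that the canonical class generates the divisor class group of a rigid licci algebra [HU1].

**Corollary 1.3.** *Let $Y\subset\mathbb P^q$ be smooth of dimension $d\ge2$, with hyperplane class $h$. Suppose that its affine cone is licci at the vertex and is not a complete intersection. Then $Y$ is simply connected and $H^i(Y;\mathbb Z)\cong H^i(\mathbb P^q;\mathbb Z)$ for $i<d$, with exactly two exceptions:*

1. *if the cone is not Gorenstein and $d=3$, then $H^2(Y)=\mathbb Zh\oplus\mathbb Zc_1(Y)$;*
2. *if the cone is Gorenstein and $d=5,6$, then $H^4(Y)=\mathbb Zh^2\oplus\mathbb Zc_2(Y)$.*

By Theorem 1.1, Gorenstein licci singularities have the vanishing topology of complete intersections up to dimension three. The analogy extends to the Milnor number $\mu=b_d(M)$ and the Tjurina number $\tau=\dim T^1_{X,0}$.

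**Theorem 1.4.** *An isolated Gorenstein licci singularity of dimension three satisfies $\tau\le\mu$. Equality holds if it is quasi-homogeneous.*

This was known for complete intersections [Gr], [LS] and for smoothable Gorenstein surfaces [Wa]. We do not prove that equality forces quasi-homogeneity.

**Remark 1.5.** Theorem 1.1 fails as soon as there are Cohen–Macaulay or Gorenstein singularities which are not licci. For determinantal threefolds given by the maximal minors of a $2\times4$ matrix, $c_1(M)$ is twice a generator. The cone over the del Pezzo surface of degree six is Gorenstein of codimension four and has smoothings with $b_2=1$ and $b_2=2$. Theorem 1.4 fails in dimension four: the cone over the quintic del Pezzo threefold has $\mu=1$ and $\tau=3$.

As in [Za2], a Lefschetz theorem reduces the problem to the regular locus of a generic model. Our models are slices of Schubert varieties in Kac–Moody flag varieties. The idea of describing licci ideals in this way is due to Guerrieri, Ni and Weyman, who proved the description in codimension three [GNW1] and conjectured it in general [GNW2]. Section 2 contains a short proof of the form we need.

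The regular loci of these models are in general not homogeneous, so we compute their homology differently. A model is contractible. In Section 3 we show that its deep strata have highly connected links, because they involve few equations. Hence the low-degree homology of the regular locus is determined by a single singular stratum, which we analyze in Section 4. The theorems are proved in Section 5.

## 2. Licci singularities as sections of Schubert varieties

### 2.1. Definitions

Adding a new variable to a licci ideal gives a licci ideal. We may therefore assume $c\ge4$. Consider the graph

$$\begin{array}{ccccccccccccc}x_{c-2}&-&\cdots&-&x_1&-&u&-&y_1&-&y_2&-&\cdots\\ &&&&&&|\\ &&&&&&z_1&-&z_2&-&\cdots\end{array}$$

The $y$-arm and the $z$-arm are finite and as long as needed. Lengthening them does not change the objects below.

Let $G$ be the associated Kac–Moody group, with opposite Borel subgroups $B=TU$ and $B^-=TU^-$ and Weyl group $W$. Each node $i$ gives a subgroup $G_i\cong \mathrm{SL}_2(\mathbb C)$, containing
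$$b_i(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad \dot s_i=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Let $L$ be the irreducible representation whose highest weight $\Lambda$ is the fundamental weight of $x_{c-2}$. By a *weight* we mean an element $\nu\in W\Lambda$. We write $e_\nu\in L$ for an extremal vector and $p_\nu$ for the corresponding coordinate on $L$.

The *label* of $\nu$ at $i$ is $\nu(i)=\langle\nu,\alpha_i^\vee\rangle$. The reflection $s_i$ adds this label to the labels of the neighbors of $i$, and then changes its sign. A *word* for $\nu$ is an expression $\nu=s_{i_k}\cdots s_{i_1}\Lambda$ in which each reflection is applied to a weight with positive label at its node. We abbreviate $s_i$ to $i$ in words.

Words are the reduced expressions of the shortest element of $W$ taking $\Lambda$ to $\nu$. Their length is $\ell(\nu)$, and the Bruhat order $\le$ is given by subwords. A word for $\nu$ can have leftmost letter $i$ if and only if $\nu(i)<0$.

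The Schubert cell $C_\nu=Ue_\nu$ is an affine space of dimension $\ell(\nu)$. It carries a $\mathbb C^*$-action contracting it to $e_\nu$ and preserving its intersections with the opposite cells $C^\rho=\mathbb C^*U^-e_\rho$. Put
$$Y_\nu^\rho=C_\nu\cap\bigcup_{\lambda\ge\rho}C^\lambda .$$
We use the following standard facts; see [Ku1, Chapter VII] and [Ka]. For normality and the Cohen–Macaulay property see [Ku2] and [KS, Lemma 3.3 and the comment after it].

* **(S1)** If $\nu(i)>0$, then $(a,q)\mapsto b_i(a)\dot s_iq$ is an isomorphism $\mathbb C\times C_\nu\to C_{s_i\nu}$, up to the sign of $e_{s_i\nu}$. If $\nu(i)=0$, then $G_i$ preserves $C_\nu$. Moreover $G_iC^\rho\subset C^\rho\cup C^{s_i\rho}$.
* **(S2)** The variety $Y^\rho_\nu$ is nonempty if and only if $\rho\le\nu$. It is then irreducible, normal and Cohen–Macaulay of codimension $\ell(\rho)$. The function $p_\rho$ vanishes on it exactly outside $C^\rho$. If $\rho(i)=1$, it vanishes to first order along $Y_\nu^{s_i\rho}$ (Chevalley's formula).
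* **(S3)** At a point of $C_\nu\cap C^\rho$, the germ of $C_\nu$ is the product of $(C_\rho,e_\rho)$ with a smooth germ, compatibly with the decompositions by opposite cells (the Kazhdan–Lusztig lemma).

### 2.2. The models

Apply to $\varepsilon_1=\Lambda$ the reflections $x_{c-2},\dots,x_1,u,y_1,y_2,\dots$ in turn, and call the resulting weights $\varepsilon_2,\varepsilon_3,\dots$. They are exactly the weights whose words do not contain $z_1$. The nonzero labels of $\varepsilon_c$ are $-1$ at $u$ and $1$ at $y_1$ and $z_1$. Put
$$\zeta_j=z_j\cdots z_1\varepsilon_c,\qquad \zeta=\zeta_1,\qquad p_i=p_{\varepsilon_i}.$$
We define two subvarieties of $C_\nu$, each empty or of codimension $c$, and three ideals:
$$V_\nu=Y_\nu^{\zeta},\qquad V'_\nu=Y_\nu^{\varepsilon_{c+1}},$$
$$\mathfrak a_\nu=(p_1,\dots,p_c),\qquad I_\nu=(p_1,p_2,\dots),\qquad I'_\nu=\mathfrak a_\nu+(p_{\zeta_1},p_{\zeta_2},\dots).$$
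Exchanging the arms $y$ and $z$ exchanges the primed and the unprimed objects.

**Lemma 2.1.** *The ideals $\mathfrak a_\nu$, $I_\nu$, $I'_\nu$ are the radical ideals of $V_\nu\cup V'_\nu$, $V_\nu$, $V_\nu'$. In particular $\mathfrak a_\nu:I_\nu=I'_\nu$.*

*Proof.* For $i<c$, every weight above $\varepsilon_i$ is $\ge\varepsilon_{i+1}$. For $i\ge c$, it is $\ge\varepsilon_{i+1}$ or $\ge z_1\varepsilon_i$. The labels at which these reflections are applied equal $1$. By (S2), the divisor of $p_i$ on the normal variety $Y_\nu^{\varepsilon_i}$ is therefore reduced. Induction on $i\le c$ gives the assertion on $\mathfrak a_\nu$.

We claim that $(p_1,\dots,p_i)$ is the ideal of $V_\nu\cup Y_\nu^{\varepsilon_{i+1}}$ for all $i\ge c$. Let $i>c$, and let $f$ vanish on this set. Then $f$ vanishes on the divisor of $p_i$ in $Y_\nu^{\varepsilon_i}$, so $f=gp_i$ there for some $g$. Since $p_i$ vanishes on $V_\nu$, the function $f-gp_i$ vanishes on $V_\nu\cup Y_\nu^{\varepsilon_i}$. The claim follows by induction.

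For large $i$ the set $Y_\nu^{\varepsilon_{i+1}}$ is empty, which gives the assertion on $I_\nu$. The one on $I'_\nu$ is symmetric. ∎

### 2.3. Linkage

The next lemma is well known, cf. [PS], [HU2].

**Lemma 2.2.** *Let $R\to S$ be a local homomorphism of regular local rings. Let $I\subset R$ be perfect of height $c$, and suppose that $IS$ has height $c$. Then $IS$ is perfect with the same Betti numbers as $I$. If $\mathfrak a\subset I$ is generated by a regular sequence of length $c$ which remains regular in $S$, then $(\mathfrak a:I)S=\mathfrak aS:IS$.*

*Proof.* By generic perfection [BV, Theorem 3.5], the minimal resolution of $R/I$ remains exact after tensoring with $S$. The ideal $(\mathfrak a:I)/\mathfrak a$ is the image of
$$\operatorname{Ext}^c_R(R/I,R)\to\operatorname{Ext}_R^c(R/\mathfrak a,R)=R/\mathfrak a.$$
Both modules are cokernels of the duals of the last maps in the resolutions, so they commute with the base change. ∎

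**Proposition 2.3.** *Every licci ideal of height $c$ in $\mathcal O=\mathcal O_{\mathbb C^N,0}$ is of the form $\varphi^*I_\nu$ for some weight $\nu$ and some holomorphic germ $\varphi\colon(\mathbb C^N,0)\to C_\nu$.*

*Proof.* The functions $p_1,\dots,p_c$ are coordinates on $C_\zeta\cong\mathbb C^c$ and generate $I_\zeta$. This settles complete intersections. Now let $J=\varphi^*I_\nu$ have height $c$, and let $\mathfrak a=(k_1,\dots,k_c)\subset J$ be generated by a regular sequence. It suffices to treat $\mathfrak a:J$.

Choose $r$ so large that $p_i$ vanishes on $C_\nu$ for all $i>r-c$. The first $r-1$ nodes of the horizontal chain generate a subgroup $H=\mathrm{SL}_r$. It acts on the column $(p_1,\dots,p_r)^T$ by the standard representation. The last $c$ entries of this column vanish along $\varphi$, so we can write
$$k_i=\sum_{j\le r-c}a_{ij}\,\varphi^*p_j+\varphi^*p_{r-c+i}.$$
The $c$ rows $(a_{ij}\mid \mathbf 1_c)$ are the first rows of some $h\in \mathrm{SL}_r(\mathcal O)$. Hence the first $c$ coordinates of $h\varphi$ generate $\mathfrak a$, and the first $r$ generate $J$.

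By (S1) we can write $\varphi=h_0\varphi_0$, where $h_0\in\mathrm{SL}_r(\mathcal O)$, the germ $\varphi_0$ maps to $C_{\nu_0}$, and $\nu_0$ has non-negative labels at the nodes of $H$. Let $B_H\subset H$ be the upper triangular subgroup and $w_0$ the longest permutation.

Every orbit of the lower unitriangular group on $H/B_H$ has $w_0B_H$ in its closure. So there is a constant lower unitriangular matrix $g$ such that $ghh_0$ takes values in the open set $B_Hw_0B_H$. By (S1), after division by a unit, $\psi=gh\varphi$ is a germ of a map to $C_{\nu'}$, where $\nu'=w_0\nu_0$.

Since $g$ is lower triangular, $\mathfrak a=\psi^*\mathfrak a_{\nu'}$ and $J=\psi^*I_{\nu'}$. Lemmas 2.1 and 2.2 give $\mathfrak a:J=\psi^*I'_{\nu'}$. Exchanging the arms $y$ and $z$ completes the step. ∎

## 3. The strata of the models

### 3.1. The stratification

Let $W'\subset W$ be generated by the $s_i$ with $i\ne z_1$. Call a weight *minimal* if its labels at all nodes other than $z_1$ are non-negative. Each $W'$-orbit contains exactly one minimal weight, which is its smallest element. For minimal $\rho$ put
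$$O^\rho=\bigcup_{\lambda\in W'\rho}C^\lambda,\qquad V_\nu^\rho=O^\rho\cap C_\nu .$$
The set $O^\rho$ is stable under $B^-$ and under all $G_i$ with $i\ne z_1$. For $\zeta\le\rho\le\nu$, the set $V^\rho_\nu$ is open and dense in $Y^\rho_\nu$, and these sets decompose $V_\nu$.

For $i\ne z_1$, the isomorphism in (S1) respects this decomposition. Together with (S3), this shows that at a point of $V_\nu^\rho$ the pair $(C_\nu,V_\nu)$ is the product of the germ of $(C_\rho,V_\rho)$ at $e_\rho$ with a smooth germ, compatibly with the decomposition. There are two consequences.

* The $V_\nu^\rho$ form a Whitney stratification with connected strata. The normal link of $V_\nu^\rho$ is the real link $\mathcal K_\rho$ of $(V_\rho,e_\rho)$.
* In Proposition 2.3 we may assume that $\nu$ is minimal and $\varphi(0)=e_\nu$.

A pair or a map is *$k$-connected* if it induces isomorphisms on $\pi_i$ for $i<k$ and a surjection on $\pi_k$. We use the local Lefschetz theorem in the following form; see [Ha2], [HL] and [GM, Part II, §1.3].

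**(L)** *Let $(Z,0)$ be a complex analytic germ of pure dimension $n$, and let $A\subset Z$ be a closed analytic subset with $Z\setminus A$ smooth. Let $Y\subset Z$ be the zero set of $k$ holomorphic functions, with $Y\cap A\subset\{0\}$. Then for a small sphere $S_\epsilon$ the pair $((Z\setminus A)\cap S_\epsilon,\;Y\cap S_\epsilon)$ is $(n-k-1)$-connected.*

In particular, a germ defined by $k$ equations in $\mathbb C^n$ has an $(n-k-2)$-connected link.

### 3.2. A normal form for words

Let $n(\nu)$ be the least number of letters $u$ in a word for $\nu$. Write $x^{[a]}=x_1x_2\cdots x_a$ for $a\ge0$, and similarly $y^{[b]}$ and $z^{[e]}$.

**Lemma 3.1.** *If $\nu$ is minimal and $n=n(\nu)\ge1$, then $\nu$ has a word*
$$z^{[e_0]}\,u\,g_1\,u\cdots u\,g_{n-1}\,u\,x^{[c-2]},\qquad e_0\ge1,$$
*in which each block $g_k$ is of the form $x^{[a]}y^{[b]}z^{[e]}$ with at least two of $a,b,e$ positive.*

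*Proof.* Take a word $g_0ug_1\cdots ug_n$ with $n$ letters $u$. Each $g_k$ lies in the product of the three symmetric groups generated by the arms. For $k=n,n-1,\dots,1$ in turn, move to the left across $u$ the largest left factor of $g_k$ generated by nodes not adjacent to $u$. What remains of $g_k$ has the form $x^{[a]}y^{[b]}z^{[e]}$.

An inner block is not empty, since the word is reduced. If it involved only one arm, a braid relation such as $uy_1u=y_1uy_1$ would lower the number of letters $u$. The labels of $\Lambda$ force $g_n=x^{[c-2]}$. Finally, $z_1$ is the only possible leftmost letter of a word for $\nu$, which forces $g_0=z^{[e_0]}$ with $e_0\ge1$. ∎

Define
$$\theta_2=u\,y_1z_1\,\varepsilon_c,\qquad \theta_{j+1}=u\,x^{[j-1]}y^{[j]}\,\theta_j\quad(2\le j<c).$$
By induction, the labels of $\theta_j$ are as follows, all others being zero. The entry at $x_{j-1}$ is absent for $j=c$.

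| node | $u$ | $x_{j-1}$ | $y_j$ | $z_1$ | $z_2$ |
|---|---|---|---|---|---|
| label of $\theta_j$ | $-1$ | $1$ | $1$ | $j-2$ | $1$ |

The weights
$$\sigma=z_1z_2\,\theta_2,\qquad \kappa_j=z_1\theta_j\quad(3\le j\le c)$$
are minimal, and $\ell(\sigma)=c+4$, $\ell(\kappa_3)=c+7$.

**Lemma 3.2.** *Let $\nu\ne\Lambda,\zeta$ be minimal.*

1. *If $z_2$ occurs in the words for $\nu$, then $\nu\ge\sigma$. In this case $n(\nu)\ge3$ unless $\nu=\sigma$.*
2. *Otherwise $\nu\ge\kappa_3$, and $n(\nu)\ge4$ unless $\nu=\kappa_3$. Moreover, either $\nu=\kappa_j$ for some $j$, or $s_{z_1}\nu\ge\lambda$ for some $\lambda\in W'\kappa_3$ with $\lambda(z_1)=0$.*
3. *The link $\mathcal K_\nu$ is $(3n(\nu)-6)$-connected.*

*Proof.* The only minimal weights with $n\le1$ are $\Lambda$ and $\zeta$, so $n=n(\nu)\ge2$. We read the word of Lemma 3.1 from the right. The labels of $\varepsilon_c$ force $g_{n-1}=y_1z_1$, so the word ends with that of $\theta_2$.

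(1) The letter $z_2$ occurs to the left of this ending, and the leftmost letter is $z_1$. Hence $\nu\ge\sigma$. If $n=2$, the labels of $\theta_2$ force $e_0=2$.

(2) By the table, the $x$-part of an inner block applied to $\theta_j$ is empty or $x^{[j-1]}$, and its $y$-part is empty or $y^{[j]}$. As long as no second $z_1$ occurs, both parts must be present, so we pass through $\theta_2,\theta_3,\dots$. Since $\theta_2(z_1)=0$, the second $z_1$ is applied to some $\theta_j$ with $j\ge3$. Thus $\nu\ge\kappa_3$.

If this $z_1$ is the leftmost letter, then $\nu=\kappa_j$ and $n=j$. Otherwise it lies in an inner block which also contains $x^{[j-1]}$ or $y^{[j]}$. Then $n\ge4$, and $s_{z_1}\nu$ is $\ge$ one of
$$u\,x_1x_2\,\kappa_3,\qquad u\,y_1y_2y_3\,\kappa_3 .$$
Both weights lie in $W'\kappa_3$ and have label $0$ at $z_1$.

(3) Let $\delta\ge1$ be the largest index such that $y_\delta$ occurs. The word contains $n$ letters $u$ and at least $2n$ letters among $x_1,y_1,z_1$. It also contains each of $x_2,\dots,x_{c-2}$ and $y_2,\dots,y_\delta$. Hence
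$$\ell(\nu)\ge 3n+(c-3)+(\delta-1).$$
By (S1), $p_i$ vanishes on $C_\nu$ for $i>c+\delta$. So $V_\nu$ is defined by $c+\delta$ equations in $\mathbb C^{\ell(\nu)}$. By (L), its link is $(\ell(\nu)-c-\delta-2)$-connected, and this number is at least $3n-6$. ∎

### 3.3. The smallest models

For a $(j-1)\times j$ matrix $A$, let $\Delta(A)\in\mathbb C^j$ be the vector of its signed maximal minors, so that $A\Delta(A)=0$.

**Lemma 3.3.** *The model $V_\sigma$ is the variety of $2\times3$ matrices of rank at most one, and*
$$V_{\kappa_j}\cong\{(A,f,a)\in\mathbb C^{(j-1)\times j}\times\mathbb C^j\times\mathbb C\;:\;Af=0,\ \ af+\Delta(A)=0\}.$$
*In particular $V_{\kappa_3}$ is given by the Pfaffians of a generic skew-symmetric $5\times5$ matrix, so it is the cone over $\operatorname{Grass}(2,5)$.*

*Proof.* We have $C_{\varepsilon_{c-1}}=e_{\varepsilon_{c-1}}+\langle e_{\varepsilon_1},\dots,e_{\varepsilon_{c-2}}\rangle$. The group $\mathrm{SL}_5$ of the nodes $y_1,u,z_1,z_2$ fixes the last $c-2$ vectors. Under it, $e_{\varepsilon_{c-1}}$ generates $\bigwedge^2\mathbb C^5$, with lowest weight $\sigma$. So $C_\sigma$ is the product of $\mathbb C^{c-2}$ with the big cell of $\operatorname{Grass}(2,5)$. The functions $p_1,\dots,p_{c-2}$ are the coordinates on the first factor, and $p_{c-1},p_c,p_{c+1}$ are the three $2\times2$ minors on the second.

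For $\kappa_j$ we use the group $H=\mathrm{SL}_r$ of the horizontal chain, with $r$ large. The vectors $e_i=e_{\varepsilon_i}$ span $\mathbb C^r$, and $e_\zeta=e_1\wedge\dots\wedge e_c$ generates $\bigwedge^c\mathbb C^r$. We have $C_\zeta=e_\zeta+\langle e_1,\dots,e_c\rangle$. By the table, $\theta_j$ is the weight of
$$e_1\wedge\dots\wedge e_{c-j}\wedge e_c\wedge\dots\wedge e_{c+j-1}.$$
By (S1), the points of $C_{\theta_j}$ are therefore $v_1\wedge\dots\wedge v_c+\sum f_iv_i$, where
$$v_i=e_i\quad(i\le c-j),\qquad v_{c-j+k}=e_{c-1+k}+\sum_{i=1}^{j-1}A_{ik}\,e_{c-j+i}\quad(1\le k\le j).$$
Write $(f_1,\dots,f_c)=(f',f)$ with $f\in\mathbb C^j$. At such a point $(p_1,\dots,p_{c+j-1})=(f',Af,f)$. The coordinates of weights $z_1\varepsilon_c,\dots,z_1\varepsilon_{c+j-1}$ are the Plücker coordinates $\Delta(A)$, up to sign.

The group $G_{z_1}$ fixes $p_i$ for $i<c$. For $i\ge c$ it acts on the pair $(p_{\varepsilon_i},p_{z_1\varepsilon_i})$ by the standard representation. Applying $b_{z_1}(a)\dot s_{z_1}$ and normalizing signs gives
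$$I_{\kappa_j}=(f',\;Af,\;af+\Delta(A)).\qquad∎$$

The variety $V_{\kappa_4}$ is the Gorenstein variety of codimension four studied by Kustin and Miller [KM].

**Corollary 3.4.** *Let $\nu\ne\Lambda,\zeta$ be minimal. Then $(V_\nu,e_\nu)$ is not a complete intersection, and the regular locus of $V_\nu$ is $V^\zeta_\nu$. The germ is Gorenstein if and only if $z_2$ does not occur in the words for $\nu$.*

*Proof.* By Lemma 3.2, the point $e_\nu$ lies in the closure of $V_\nu^\sigma$ or of $V_\nu^{\kappa_3}$. Neither transversal singularity is a complete intersection, and the first is not Gorenstein. The same argument applies to every stratum other than $V_\nu^\zeta$. If $z_2$ does not occur, the canonical module $I'_\nu/\mathfrak a_\nu$ is generated by $p_\zeta$, so $V_\nu$ is Gorenstein. ∎

## 4. Homology of the regular locus

**Lemma 4.1.** *The link $\mathcal K_\sigma$ is simply connected, $H_2(\mathcal K_\sigma)\cong\mathbb Z$, and $c_1$ generates $H^2$. The link $\mathcal K_{\kappa_3}$ is $3$-connected, $H_4(\mathcal K_{\kappa_3})\cong\mathbb Z$, $H_5(\mathcal K_{\kappa_3})=0$, and $c_2$ generates $H^4$.*

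*Proof.* These are circle bundles over $\mathbb P^1\times\mathbb P^2$ and $\operatorname{Grass}(2,5)$. Their Euler class is, up to sign, the primitive hyperplane class $h$, so they are simply connected. The tangent bundles of the punctured cones are stably pulled back from the bases.

In the first case $H^2=\mathbb Z^2/(1,1)$ and $c_1=(2,3)$.

In the second case, Pieri's formula shows that multiplication by $h$ is bijective on $H^0$ and $H^4$. On $H^2$ it is injective, with cokernel $\mathbb Z$ generated by $c_2(S)$, where $S$ is the tautological subbundle. The Gysin sequence gives the homology. The tangent bundle is $S^\vee\otimes Q$, and its second Chern class is congruent to $c_2(S)$ modulo $h$. ∎

**Lemma 4.2.** *If $\nu\ge\kappa_3$ and $z_2$ does not occur in the words for $\nu$, then the stratum $\mathcal S_\nu=V_\nu^{\kappa_3}$ is simply connected.*

*Proof.* We use induction on $\ell(\nu)$. If $\nu$ is not minimal, then $\mathcal S_\nu\cong\mathbb C\times\mathcal S_{s_i\nu}$ for some $s_i\nu<\nu$. So let $\nu$ be minimal, and consider the two cases of Lemma 3.2(2). Recall that the fundamental group of a nonempty Zariski open subset of a smooth irreducible variety surjects onto that of the variety.

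Suppose that $\nu=\kappa_j$. By Lemma 3.3, $V_{\kappa_j}$ is smooth where $a\ne0$, since there $f$ is determined by $A$ and $a$. It is also smooth where $f\ne0$. Indeed, there $Af=0$ defines a vector bundle over $\mathbb C^j\setminus\{0\}$, on which $\Delta(A)$ is a multiple of $f$, so that $a$ is determined.

Thus $\mathcal S_\nu$ lies in the matrix space $\{a=0,\ f=0\}$. It is stable under the group $\mathrm{SL}_{j-1}\times\mathrm{SL}_j$ of the nodes $x_1,\dots,x_{j-2}$ and $y_1,\dots,y_{j-1}$. Being irreducible, it contains the matrices of some rank $k<j$ as a dense open subset. These form a bundle over $\operatorname{Grass}(k,j-1)$ whose fiber is the simply connected space of $k$-frames in $\mathbb C^j$. Hence $\mathcal S_\nu$ is simply connected.

In the other case put $\nu'=s_{z_1}\nu$, so that $\nu'\ge\lambda\ge\kappa_3$. Write the points of $C_\nu$ as $b(a)\dot sq$ with $q\in C_{\nu'}$, omitting the index $z_1$. For $a\neq0$ we have
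$$b(a)\dot s=\begin{pmatrix}a&0\\1&a^{-1}\end{pmatrix}b(-a^{-1}).$$
The first factor preserves $O^{\kappa_3}$, and the second preserves $C_{\nu'}$. Therefore
$$\mathcal S_\nu\cap\{a\ne0\}\cong\mathbb C^*\times\mathcal S_{\nu'} .$$
By induction, $\pi_1(\mathcal S_\nu)$ is generated by any loop in this open set along which $a$ has winding number one.

Choose $q\in C_{\nu'}\cap C^\lambda$. Since $\lambda(z_1)=0$, the group $G_{z_1}$ preserves $C^\lambda\subset O^{\kappa_3}$. So the whole line $\{b(a)\dot sq: a\in\mathbb C\}$ lies in $\mathcal S_\nu$. Its unit circle is such a loop, and it is contractible in the line. ∎

**Proposition 4.3.** *Let $\nu\neq\Lambda,\zeta$ be minimal and $V=V_\nu$.*

1. *If $V$ is not Gorenstein, then $V_{\rm reg}$ is simply connected, $H_2(V_{\rm reg})\cong\mathbb Z$, and $c_1$ generates $H^2$.*
2. *If $V$ is Gorenstein, then $V_{\rm reg}$ is $3$-connected, $H_4(V_{\rm reg})\cong\mathbb Z$, $H_5(V_{\rm reg})=0$, and $c_2$ generates $H^4$.*

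*Proof.* Let $Z$ be an open union of strata, and let $\mathcal S$ be a stratum closed in $Z$, with normal link $\mathcal K$. A tubular neighborhood of $\mathcal S$ is a bundle of cones over $\mathcal K$. Hence $(Z,Z\setminus\mathcal S)$ is $(k+1)$-connected if $\mathcal K$ is $k$-connected, and there is a spectral sequence
$$H_p\big(\mathcal S;\tilde H_{q-1}(\mathcal K)\big)\Rightarrow H_{p+q}(Z,Z\setminus\mathcal S)\tag{4.1}$$
with local coefficients.

Put $\mathcal S=V_\nu^\sigma$ in case (1) and $\mathcal S=V_\nu^{\kappa_3}$ in case (2). By Lemma 3.2, the set $V^1=V_{\rm reg}\cup\mathcal S$ is open in $V$. It is obtained from the contractible space $V$ by removing the other singular strata in order of increasing dimension.

(1) The removed strata have $n\ge3$, so their links are $3$-connected by Lemma 3.2. Hence $V^1$ is $3$-connected. The pair $(V^1,V_{\rm reg})$ is $2$-connected by Lemma 4.1, so $V_{\rm reg}$ is simply connected.

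The local system $H_2(\mathcal K_\sigma)$ on $\mathcal S$ is trivial, because $c_1(V_{\rm reg})$ restricts to a generator on each normal link. Since $\mathcal S$ is connected, (4.1) gives
$$H_2(V_{\rm reg})\cong H_3(V^1,V_{\rm reg})\cong H_0(\mathcal S)=\mathbb Z .$$
The class $c_1$ takes the value $\pm1$ on a cycle in a normal link, so it generates $H^2$.

(2) The removed strata have $n\ge4$, so their links are $6$-connected. Hence $V^1$ is $6$-connected. The pair $(V^1,V_{\rm reg})$ is $4$-connected, so $V_{\rm reg}$ is $3$-connected. Now $c_2$ trivializes the local system $H_4(\mathcal K_{\kappa_3})$. From (4.1) and Lemmas 4.1 and 4.2 we get
$$H_4(V_{\rm reg})\cong H_0(\mathcal S)=\mathbb Z,\qquad H_5(V_{\rm reg})\cong H_1(\mathcal S)=0 .$$
As before, $c_2$ generates $H^4$. ∎

When $c_1=0$, Wu's formula reads $\mathrm{Sq}^2c_2=c_3 \bmod 2$. The next result will therefore control the attaching maps of the $6$-cells.

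**Proposition 4.4.** *In case (2) of Proposition 4.3, at least one of the following holds:*

* *$c_3(V_{\rm reg})$ is nonzero modulo $2$;*
* *$I_\nu$ is generated by $c+2$ elements;*
* *$I_\nu$ is generated by a Gorenstein ideal of height three together with $c-3$ elements.*

*Proof.* The word of Lemma 3.1 ends with that of $\theta_3$. Consider the part to the left of this ending.

If it does not contain $y_3$, then $I_\nu=(p_1,\dots,p_{c+2})$.

If it does not contain $x_2$, then $\nu$ is obtained from $\varepsilon_{c-2}$ by reflections at $x_1,u,z_1$ and the nodes $y_k$. The subgroups of these nodes fix $e_{\varepsilon_1},\dots,e_{\varepsilon_{c-3}}$. By (S1), the functions $p_1,\dots,p_{c-3}$ are then part of a coordinate system on $C_\nu$, and the other generators of $I_\nu$ do not involve them. These other generators define a Gorenstein ideal of height three.

If it contains both $x_2$ and $y_3$, then $\nu\ge z_1u\,x^{[2]}y^{[3]}\theta_3=\kappa_4$. So $P=V_{\kappa_4}$ occurs as a normal slice in $V$, and it suffices to show that $\mathrm{Sq}^2$ is nonzero on $H^4(P_{\rm reg};\mathbb Z/2)$.

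We use the coordinates of Lemma 3.3, with $A$ of size $3\times4$ and $\dim P=13$. The singular locus of $P$ has dimension $6$ and consists of matrices of bounded rank in $\{f=0,a=0\}$. It is therefore $\{f=0,\ a=0,\ \operatorname{rank}A\le1\}$. Let
$$P^*=P\setminus\{f=0,\ \operatorname{rank}A\le1\}.$$
This is the complement of a subvariety of codimension $6$ in $P_{\rm reg}$, so it has the same cohomology in degrees $\le10$. It contains the closed submanifold
$$Z=P^*\cap\{f=0\}=\{\operatorname{rank}A=2\}\times\mathbb C$$
of codimension two. The complement $P^*\setminus Z$ is a vector bundle over $\mathbb C^4\setminus\{0\}\simeq S^7$. Hence the Gysin map $i_*\colon H^2(Z;\mathbb Z/2)\to H^6(P^*;\mathbb Z/2)$ is injective.

Since $H^2(P^*)=0$, Thom's formula gives $\mathrm{Sq}^2[Z]=i_*c_1(Z)$. The manifold $Z$ contains a copy of $\mathcal K_\sigma$, namely the normal link of the matrices of rank one. So $c_1(Z)$ is nonzero modulo $2$ by Lemma 4.1, and $\mathrm{Sq}^2[Z]\ne0$. ∎

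## 5. Implications for the vanishing topology

### 5.1. Proof of Theorem 1.2 and Corollary 1.3

Write $X=\varphi^{-1}(V)$ with $V=V_\nu$, $\nu$ minimal and $\varphi(0)=e_\nu$. By Lemma 2.2, the germs $(X,x)$ and $(V,\varphi(x))$ have the same Betti numbers for all $x\in X$. In particular $\nu\ne\zeta$, and $X$ is Gorenstein if and only if $V$ is.

By Corollary 3.4, $\varphi$ maps $X_{\rm reg}$ to $V_{\rm reg}$. The normal bundle of $X_{\rm reg}$ is the pullback of that of $V_{\rm reg}$, so $\varphi$ preserves Chern classes. The preimage of $Y_\nu^\sigma$, respectively $Y_\nu^{\kappa_3}$, consists of singular points and has codimension at most $4$, respectively $7$, in $X$. This gives the bounds on $m$.

We claim that
$$\varphi\colon X_{\rm reg}\to V_{\rm reg}\quad\text{is }(m-1)\text{-connected}.\tag{5.1}$$
Suppose first that $\dim X=m$, so that the singularity is isolated. Put $Z=\mathbb C^N\times V$ and $A=\mathbb C^N\times V_{\rm sing}$. The graph of $\varphi$ exhibits $X$ as the zero set of $\ell(\nu)$ functions on $Z$. We have $\dim Z=m+\ell(\nu)$, and $X$ meets $A$ only at the base point. Because of the contracting $\mathbb C^*$-action, the projection $(Z\setminus A)\cap S_\epsilon\to V_{\rm reg}$ is a homotopy equivalence. So (5.1) follows from (L).

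In general, a generic linear section of $X$ of dimension $m$ has an isolated singularity and meets $X_{\rm sing}$ only at $0$. Its link maps $(m-1)$-connectedly to $X_{\rm reg}$ by (L), and to $V_{\rm reg}$ by the previous case. This proves (5.1). Theorem 1.2 now follows from Proposition 4.3.

For Corollary 1.3, apply Theorem 1.2 with $m=d+1$ to the cone over $Y$. Its link $\mathcal K$ is a circle bundle over $Y$, so $Y$ is simply connected. The odd cohomology of $\mathcal K$ vanishes below degree $d$. By the Gysin sequence, the same holds for $Y$, and for even $i<d$ there are exact sequences
$$0\to H^{i-2}(Y)\xrightarrow{\;h\;}H^i(Y)\to H^i(\mathcal K)\to0 .$$
The corollary follows. ∎

### 5.2. Proof of Theorem 1.1

Let $f\colon(\mathcal X,0)\to(\mathbb C,0)$ be the smoothing, embedded in $\mathbb C^N\times\mathbb C$. The germ $\mathcal X$ has an isolated singularity and the same Betti numbers as $X$.

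It is also licci. To see this, lift the regular sequence of the first link of $X$ to the ideal of $\mathcal X$. By Lemma 2.2, the resulting link is a flat deformation of the link of $X$. Repeating this, we arrive at a flat deformation of a complete intersection, which is a complete intersection.

Thus $\mathcal X$ is the preimage of a model $V=V_\nu$, and Section 5.1 applies with $m=d+1$. This gives the bounds on $d$.

The link of $\mathcal X$ is an open book with page $M$, and the Stein manifold $M$ has a handle decomposition with handles of index at most $d$. So the link is obtained from a thickened page by attaching handles of index at least $d+1$. Together with (5.1), this shows that
$$M\to V_{\rm reg}\quad\text{is }d\text{-connected}.$$
This map preserves Chern classes.

By Proposition 4.3, $M$ is simply connected. Its reduced homology below degree $d$ vanishes, except for $H_2\cong\mathbb Z$ in the non-Gorenstein case with $d=3$, and $H_4\cong\mathbb Z$ in the Gorenstein case with $d\ge5$. The group $H_d(M)$ is free and surjects onto $H_d(V_{\rm reg})$. Hence $c_1$, respectively $c_2$ for $d\ge4$, takes the value $1$ on some class.

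Since the homology is free, $M$ has a cell structure with one cell for each element of a homology basis [Hat, Proposition 4C.1]. Except in the Gorenstein case with $d=6$, the cells of positive dimension lie in at most two consecutive dimensions. Their attaching maps have degree zero and are therefore null-homotopic. This proves the theorem in those cases.

Let $X$ be Gorenstein with $d=6$. The $6$-cells are attached to $S^4$ by a homomorphism
$$H_6(M)\to\pi_5(S^4)=\mathbb Z/2 ,$$
which is evaluation of $\mathrm{Sq}^2c_2=c_3(M)\bmod2$. After a change of basis, at most one cell is attached nontrivially, and then it forms $\Sigma^2\mathbb{CP}^2$. It remains to show that $c_3(M)$ is even exactly when $X$ is special.

Suppose that $X$ is not special. By Lemma 2.2, the last two alternatives of Proposition 4.4 would make $X$ special. So $c_3(V_{\rm reg})$ is nonzero modulo $2$. The map $H^6(V_{\rm reg};\mathbb Z/2)\to H^6(M;\mathbb Z/2)$ is injective, so $c_3(M)$ is nonzero modulo $2$ as well.

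Suppose that the ideal of $X$ has $c+2$ generators. Then the conormal bundle of $M$ is the quotient of a trivial bundle by a subbundle $E$ of rank two. So $TM$ is stably isomorphic to $E^\vee$, and $c_3(M)=0$.

Finally, suppose that $X$ is cut out by a regular sequence in a Gorenstein germ of codimension three. That germ is defined by the Pfaffians of a skew-symmetric matrix [BE]. The semi-universal base of an isolated licci singularity is smooth [Bu], [He], so $M$ does not depend on the smoothing. We may therefore compute it by adding generic constants to the matrix and to the regular sequence.

The normal bundle of $M$ is then stably the pullback of the rank three normal bundle $\mathcal N$ of the regular part of the generic Pfaffian variety. The class $c_3(\mathcal N)$ is the self-intersection class. It is restricted from the complement of the singular locus in the space of skew-symmetric matrices. That locus has codimension $10$, so the complement has $H^6=0$. Since also $c_1(M)=0$, we get $c_3(M)=0$. ∎

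**Remark 5.1.** Conversely, an isolated licci singularity within the bounds of Theorem 1.1 is smoothable. By Sard's theorem, a generic small translate of $\varphi$ misses $V_{\rm sing}$ and is transverse to $V_{\rm reg}$. Generic linear sections of $V_\sigma$, $V_{\kappa_3}$ and $V_{\kappa_4}$ realize all cases of the theorem.

### 5.3. Proof of Theorem 1.4

We adapt the method of Greuel [Gr] and Looijenga–Steenbrink [LS]. Let $f\colon\mathcal X\to\mathbb C$ be a smoothing. Write $X^*$ and $\mathcal X^*$ for the complements of the singular point. By Theorem 1.1, or by Hamm's theorem if $X$ is a complete intersection, $\chi(M)=1-\mu$.

We use Buchweitz's theorem that the conormal module of a Gorenstein licci germ is Cohen–Macaulay [Bu]. It applies to both $X$ and $\mathcal X$.

Let $\mathcal A^p$ be the stalk at $0$ of the direct image of $\Omega^p_{\mathcal X^*/\mathbb C}$, and let $\mathcal B^p$ be that of $\Omega^p_{X^*}$. These are finite modules. The coherence theorem for relative de Rham complexes [BG], [vS] says that the cohomology modules of $\mathcal A^\bullet$ are finite over $\mathbb C\{f\}$, with ranks $b_i(M)$. Hence $\chi(\mathcal A^\bullet/f\mathcal A^\bullet)=\chi(M)$.

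The inclusion $\mathcal A^p/f\mathcal A^p\subset\mathcal B^p$ has a cokernel of finite length $l_p$, which embeds in $H^1(\mathcal X^*,\Omega^p_{\mathcal X^*/\mathbb C})$.

* We have $l_0=l_3=0$, because $\mathcal X$ is Gorenstein of dimension four.
* Let $\mathcal I$ be the ideal of $\mathcal X$. On $\mathcal X^*$ there is an exact sequence
$$0\to\mathcal I/\mathcal I^2\to\mathcal O^N\to\Omega^1_{\mathcal X^*/\mathbb C}\to0 .$$
The first two terms have depth four at $0$, so $l_1=0$.
* A generator of the canonical module identifies $2$-forms with vector fields. So $l_2$ is the length of the cokernel of $\Theta_{\mathcal X/\mathbb C}\to\Theta_X$. By [GL] this is the dimension of the smoothing component. It equals $\tau$, since the semi-universal base is smooth.

Thus $\chi(\mathcal B^\bullet)=1-\mu+\tau$. With $h^p=\dim H^p(\mathcal B^\bullet)$, this reads
$$\mu-\tau=h^1-h^2+h^3 .\tag{5.2}$$

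We show that $h^2\le h^3$. Let $\mathcal K$ be the link of $X$, with its mixed Hodge structure [St]. Let $\tilde X\to X$ be a good resolution with exceptional divisor $E$.

Since $H^1(X^*,\mathcal O)=0$, the Hodge–de Rham spectral sequence of $X^*$ shows that $H^2(\mathcal B^\bullet)$ injects into $H^2(\mathcal K;\mathbb C)$. Closed $2$-forms on $X^*$ extend holomorphically to $\tilde X$ [SS], so the image lies in $F^2$. The weights of $H^2(\mathcal K)$ are at most $2$. Hodge symmetry and Poincaré duality therefore give
$$h^2\le\dim F^2H^2(\mathcal K)\le\dim \operatorname{Gr}_F^0H^2(\mathcal K)=\dim F^3H^3(\mathcal K).$$
Now $F^3H^3(\mathcal K)=H^0(E,\Omega^3_{\tilde X}(\log E)\otimes\mathcal O_E)$. By the Grauert–Riemenschneider theorem, its elements lift to logarithmic $3$-forms on $\tilde X$. So it lies in the image of $H^3(\mathcal B^\bullet)$, and its dimension is at most $h^3$. By (5.2), $\tau\le\mu$.

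Suppose now that $X$ is quasi-homogeneous, with Euler vector field $\xi$. By Cartan's formula, $\mathcal B^\bullet$ has the same cohomology as its finite-dimensional part $\mathcal B^\bullet_0$ of weight zero. Clearly $\mathcal B^0_0=\mathbb C$.

The conormal module of $X$ is Cohen–Macaulay, so $\Omega^1_X$ has depth at least two and equals $\mathcal B^1$. Its weights are positive, hence $\mathcal B^1_0=0$.

Since $\xi$ has no zeros on $X^*$, contraction with $\xi$ gives an exact sequence $0\to\mathcal B^3\to\mathcal B^2\to\mathcal B^1$. Therefore $\mathcal B^3_0\cong\mathcal B_0^2$. It follows that $\chi(\mathcal B^\bullet)=1$, which means $\mu=\tau$. ∎
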